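\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\bz}{\mathbf z}
\newcommand{\bm}{\mathbf m}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\bv}{\boldsymbol\varpi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
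\numberwithin{equation}{section}

\begin{document}

\title{On selection of standing waves in the 1D cubic Schr\"odinger equation without threshold hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that small $H^1$ solutions of the defocusing cubic NLS on the line, with an exponentially decaying potential, converge in $L^\infty(\R)$ to the orbit of a single standing wave. Threshold resonances are allowed, and no symmetry or repulsivity is needed. With at most one eigenvalue the result is unconditional. With more eigenvalues we assume finitely many non-resonance conditions and a Fermi Golden Rule which may hold at any order, and we verify these assumptions on an open and dense set of potentials. The treatment of low frequencies rests on estimates valid for every such potential and for data of any size. They also yield a compact set which attracts all $H^1$ solutions in $L^\infty(\R)$.
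\end{abstract}

\section{Introduction}

The subject of this paper is the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu=Hu+|u|^2u,\qquad H:=-\partial_x^2+V,\qquad (t,x)\in\R^{1+1}.
\end{equation}
We fix $a_0>0$ and take $V$ in the Banach space $\mathcal V$ of real $C^1$ functions with
\begin{equation}\label{V}
e^{a_0|x|}\bigl(|V(x)|+|V'(x)|\bigr)\to0\quad\text{as }|x|\to\infty,
\end{equation}
normed by the supremum of this expression. The eigenvalues of $H$ are simple, and we list them as $\omega_1<\dots<\omega_N<0$, where $N\ge0$.

\begin{remark}
We write $\dot f=\partial_tf$, $f'=\partial_xf$, $\jx=\sqrt{1+x^2}$, $(f,g)=\int f\bar g\,dx$ and $\langle f,g\rangle=\Re(f,g)$. The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $V$ and on the objects fixed in terms of $V$. Any other dependence is shown by a subscript.
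\end{remark}

Equation \eqref{nls} is globally well posed in $H^1$ and in $H^2$, with uniqueness in $L^\infty_{\rm loc}(\R,H^1)$, see \cite{Caz}. By conservation of mass and energy, every solution is bounded in $H^1$, and $\|u(t)\|_{H^1}\lesssim\|u(0)\|_{H^1}$ for small data. All the integral identities below are computed for $H^2$ solutions and extend to $H^1$ by approximation.

A branch of small standing waves bifurcates from each eigenvalue. Cuccagna and Maeda \cite[Theorem 1.15]{CM22} proved, for $N\ge2$, that each small solution approaches one of these waves locally in space. They need three hypotheses: the $\omega_j$ are rationally independent, a Fermi Golden Rule (FGR) holds for every minimal resonant monomial, and $N$ Darboux transformations turn $V$ into a repulsive potential. Later, in \cite{CM24}, they treated the case $N=1$ assuming that $0$ is not a resonance of $H$, and pointed out that the same condition can replace repulsivity in \cite{CM22}.

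We remove every condition at the threshold, weaken the other two hypotheses, prove that what remains is generic, and obtain convergence uniformly on the whole line.

\subsection{Set up}

Let $\phi_j$ be a real eigenfunction for $\omega_j$ with $\|\phi_j\|_{L^2}=1$. We use standard facts about the equation $Hf=\mu f$, see \cite{DT}. For $\mu>0$ all its solutions are bounded, together with their derivatives, and no nonzero solution is in $L^2$. For $\mu=0$ the bounded solutions form a space of dimension at most $1$. If the dimension is $1$, we say that $0$ is a \emph{resonance} and we fix a real generator $\psi$. It has nonzero limits at $\pm\infty$, and $|\psi'|\lesssim e^{-a_0|x|}$. If $0$ is not a resonance, we set $\psi=0$.

\subsubsection{The Fermi Golden Rule assumption}

Set $\bo=(\omega_1,\dots,\omega_N)$ and $\|\bm\|=\sum|m_j|$. For an integer $n_*\ge1$ let
\[
\mathbf M=\Bigl\{\bm\in\mathbb Z^N:\ \sum m_j=1,\ \|\bm\|\le2n_*+1\Bigr\},\qquad
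\mathbf R=\{\bm\in\mathbf M:\ \bm\cdot\bo>0\}.
\]

\begin{assumption}\label{A1}
The numbers $\bm\cdot\bo$, $\bm\in\mathbf M$, are nonzero and pairwise distinct.
\end{assumption}

Given $j<k$, put $\Omega=\omega_k-\omega_j$, $\mu_l=\omega_k+l\Omega$ and $\nu_l=\omega_j-l\Omega$. Starting from $p_0=\phi_k$ and $q_0=\phi_j$, consider the recursion
\begin{equation}\label{rec}
\begin{aligned}
(H-\mu_l)p_l+\sum_{l_1+l_2+l_3=l-1}p_{l_1}p_{l_2}q_{l_3}&=0,\\
(H-\nu_l)q_l+\sum_{l_1+l_2+l_3=l-1}q_{l_1}q_{l_2}p_{l_3}&=0 .
\end{aligned}
\end{equation}
We call it \emph{solvable up to order $n$} if it has solutions $p_l,q_l\in H^2$ for $1\le l\le n$. Let $n_{jk}$ be the least $l$ with $\mu_l>0$. Every step $l\ge n_{jk}$ imposes two orthogonality conditions.

\begin{assumption}\label{A2}
For no pair $j<k$ is \eqref{rec} solvable up to order $n_*$.
\end{assumption}

\begin{remark}
We ask that the two assumptions hold for some $n_*$, however large. They are automatic if $N\le1$. Rational independence gives Assumption \ref{A1} for all $n_*$. The FGR of \cite{CM22} requires \eqref{rec} to break down at the first possible step $n_{jk}$, and it also involves monomials in three or more modes. So it implies Assumption \ref{A2} with $n_*=\max n_{jk}$.
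\end{remark}

\subsubsection{Refined profile}

Fix $a\in(0,a_0)$ with $a^2<|\bm\cdot\bo|$ for all $\bm\in\mathbf M$. For $s=0,2$ let $\Sigma^s$ be the space of $C^s$ functions with finite norm $\sum_{l\le s}\|e^{a|x|}f^{(l)}\|_{L^\infty}$. Then $\phi_j\in\Sigma^2$.

A \emph{dual pair} at $\mu>0$ is a pair $g=(g^1,g^2)$ of real functions in $C_c^\infty$ which is dual, for $(\cdot,\cdot)$, to a real basis of the solutions of $Hf=\mu f$. For $\bm\in\mathbf R$ fix a dual pair $g_\bm$ at $\bm\cdot\bo$ which is orthogonal to $\psi$ and to all the $\phi_j$. This is possible because solutions belonging to different values of $\mu$ are linearly independent. For $Y=(Y_\bm)\in(\C^2)^{\mathbf R}$ set
\[
GY=\sum_{\bm\in\mathbf R}Y_\bm\cdot g_\bm,\qquad(\Lambda Y)_\bm=(\bm\cdot\bo)Y_\bm .
\]
For $\bz\in\C^N$ let $\bz^\bm=\prod_{m_j\ge0}z_j^{m_j}\prod_{m_j<0}\bar z_j^{\,-m_j}$ and $\bs=(|z_1|^2,\dots,|z_N|^2)$. The next statement extends the refined profile of \cite{CM21} beyond the first resonant order.

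\begin{proposition}\label{prop:rp}
Under Assumptions \ref{A1} and \ref{A2} there are smooth real functions of $\bs$ near $0$,
\[
f_\bm\in\Sigma^2\ (\bm\in\mathbf M),\qquad\gamma_\bm\in\R^2\ (\bm\in\mathbf R),\qquad\bv\in\R^N,
\]
with $f_{\be_j}(0)=\phi_j$ and $\bv(0)=\bo$, such that $\phi[\bz]:=\sum_{\bm\in\mathbf M}\bz^\bm f_\bm$ and $Z:=(\bz^\bm\gamma_\bm)_{\bm\in\mathbf R}$ satisfy
\begin{gather}
-\im D_\bz\phi[\bz](\im\bv\bz)=H\phi[\bz]+|\phi[\bz]|^2\phi[\bz]-GZ-\cR[\bz],\label{rp}\\
\max_{j\ne k}|z_jz_k|^{n_*+1}\lesssim|\bz|\,|Z|,\qquad\|\cR[\bz]\|_{\Sigma^0}\lesssim|\bz|^2|Z|.\label{rpest}
\end{gather}
Here $\bv\bz=(\varpi_1z_1,\dots,\varpi_Nz_N)$.
\end{proposition}

Since $Z=0$ at $\bz=r\be_j$, the functions $e^{-\im\varpi_jt}\phi[r\be_j]$ are exact standing waves. If $N=0$, we put $\phi[\bz]=0$.

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $V\in\mathcal V$. If $N\ge2$, suppose that Assumptions \ref{A1} and \ref{A2} hold for some $n_*$. Then there is $\delta_0>0$ such that every solution of \eqref{nls} with $\delta:=\|u(0)\|_{H^1}<\delta_0$ can be written as
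\begin{equation}\label{main1}
u(t)=\phi[\bz(t)]+\eta(t),\qquad|\bz(t)|+\|\eta(t)\|_{H^1}\lesssim\delta,
\end{equation}
where $\bz\in C^1(\R,\C^N)$, $\eta\in C(\R,H^1)$ and
\begin{equation}\label{main2}
\lim_{t\to+\infty}\bigl(\|\eta(t)\|_{L^\infty(\R)}+|\dot\bz+\im\bv\bz|\bigr)=0 .
\end{equation}
If $N\ge1$, there are $j\in\{1,\dots,N\}$ and $r_+\ge0$ such that
\begin{equation}\label{main3}
\lim_{t\to+\infty}|z_j(t)|=r_+,\qquad\lim_{t\to+\infty}z_k(t)=0\quad\text{for }k\ne j .
\end{equation}
In particular $\inf_\theta\|u(t)-e^{\im\theta}\phi[r_+\be_j]\|_{L^\infty(\R)}\to0$. If $0$ is not a resonance, then also, for every $\alpha>0$,
\begin{equation}\label{main4}
\|\dot\bz+\im\bv\bz\|_{L^2(\R)}+\|Z\|_{L^2(\R)}+\|e^{-\alpha\jx}\eta\|_{L^2(\R,H^1)}\lesssim_\alpha\delta .
\end{equation}
\end{theorem}

Estimate \eqref{main4} is the counterpart of the integrated estimate in \cite{CM22}. In the presence of a resonance it fails already for the linear flow.

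\begin{theorem}\label{thm:gen}
\begin{enumerate}
\item[(i)] The hypotheses of Theorem \ref{thm:main} hold on an open and dense subset of $\mathcal V$.
\item[(ii)] Let $V\in\mathcal V$ have compact support, and let $j<k$ and $n\ge n_{jk}$. Suppose that $\mu_l$ and $\nu_l$ are neither $0$ nor eigenvalues for $1\le l\le n$, and that \eqref{rec} is solvable up to order $n$. Then, near $V$, the potentials for which \eqref{rec} is solvable up to order $n$ form a submanifold of codimension $2(n-n_{jk}+1)$.
\end{enumerate}
\end{theorem}

Thus, in the setting of (ii), the usual FGR for a pair of modes fails in codimension $2$, while failure at all orders has infinite codimension. The last result needs neither smallness nor spectral assumptions.

\begin{theorem}\label{thm:att}
For every $V\in\mathcal V$ there is a constant $C_V$ with the following property. Let $\mathcal A$ be the set of data whose solution $v$ of \eqref{nls} satisfies
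\begin{equation}\label{att}
\|v(t)\|_{H^1}\le C_V,\qquad\int_{|x|\ge R}|v(t)|^2dx\le\frac{C_V}R\qquad\text{for all }t\in\R,\ R\ge1 .
\end{equation}
Then $\mathcal A$ is invariant and compact in $L^2\cap L^\infty$, and every $H^1$ solution of \eqref{nls} satisfies $\operatorname{dist}_{L^\infty}(u(t),\mathcal A)\to0$ as $t\to+\infty$.
\end{theorem}

\begin{example}
Let $V=-6\sech^2x$. Then $\bo=(-4,-1)$ and $\psi=3\tanh^2x-1$, so the eigenvalues are rationally dependent and $0$ is a resonance. For $n_*=1$ the numbers $\bm\cdot\bo$ are $-7,-4,-1,2$. The source $\phi_2^2\phi_1$ in \eqref{rec} is a multiple of $\sech^4x-\sech^6x$, and $e^{\im\sqrt2x}(\sech^2x+\im\sqrt2\tanh x)$ solves $Hf=2f$. The integrals $F_n=\int e^{\im\sqrt2x}\sech^nx\,dx$ satisfy $F_{n+2}=\frac{n^2+2}{n(n+1)}F_n$ and $F_2=\pi\sqrt2/\sinh(\pi/\sqrt2)$. Hence the integral of the product of these two functions is
\[
\tfrac43F_6-F_8-\tfrac12F_4=-\tfrac4{35}F_2\ne0,
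\]
and Theorem \ref{thm:main} applies.
\end{example}

\begin{remark}
For $N\ge2$ we do not prove selection for \emph{every} potential. By Theorem \ref{thm:att}, convergence to the set of standing waves would follow if all small solutions satisfying \eqref{att} were standing waves. Without Assumptions \ref{A1} and \ref{A2} this is a problem of nonexistence of breathers, which we leave open. We know of no potential for which \eqref{rec} is solvable at all orders.
\end{remark}

Selection in three dimensions was studied by Soffer and Weinstein \cite{SW04} and, for general spectra, in \cite{CM15}. In one dimension the cubic term is long range. Besides \cite{CM22,CM24}, there is the result of Chen \cite{Chen} for weighted data, with $N=1$ and no resonance. When $0$ is a resonance and $N=0$, Chen and Pusateri \cite{CP} proved modified scattering under a symmetry condition on $\psi$, and Polneau \cite{Pol} obtained decay up to exponentially long times without it. These papers use weighted data and give decay rates, which are not available in $H^1$. For the difficulties caused by a resonance in the energy space, see Palacios and Pusateri \cite{PP}.

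Our virial estimate for $\eta$ starts from that of Kowalczyk, Martel and Mu\~noz \cite{KMM}. The plan of closing it by a smoothing estimate is due to Cuccagna and Maeda \cite{CM25,CM24}. Detecting the discrete modes by testing against generalized eigenfunctions goes back to Kowalczyk and Martel \cite{KM}. The FGR appears as an obstruction to formal expansions in \cite{SW99}, and the use of a later coefficient when the first one vanishes is anticipated by Gang Zhou \cite{GZ}.

Theorem \ref{thm:att} is a one-dimensional analogue of Tao's attractor for radial solutions in high dimensions \cite{Tao}. Its proof uses exterior Morawetz and interaction Morawetz functionals. Such functionals were used by Soffer and Stewart \cite{SS} for short range powers; the underlying interaction identity is that of \cite{PV,CGT}. Slowly varying scales in Morawetz estimates occur in Dodson \cite{Dod}.

Two further ideas deal with the resonance. First, we modify the virial operator so that $\psi$ becomes an eigenfunction of it. The defocusing sign then controls the component of $\eta$ along $\psi$, up to an error which is not integrable in time. Second, we show that the momentum radiated to each side converges, with an error $O(\lambda^{-2})$ at distance $\lambda$. This lets us use the virial estimate on selected time intervals, where that error is harmless.

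\section{Refined profile and modulation coordinates}

\begin{lemma}\label{lem:iso}
Let $|\mu|>a^2$. The following maps between real Banach spaces are isomorphisms onto $\Sigma^0$:
\begin{enumerate}
\item[(i)] $f\mapsto(H-\mu)f$ on $\Sigma^2$, if $\mu<0$ is not an eigenvalue;
\item[(ii)] $(f,\nu)\mapsto(H-\mu)f-\nu\phi_j$ on $\{f\in\Sigma^2:(f,\phi_j)=0\}\times\R$, if $\mu=\omega_j$;
\item[(iii)] $(f,\gamma)\mapsto(H-\mu)f-\gamma\cdot g$ on $\Sigma^2\times\R^2$, if $\mu>0$ and $g$ is a dual pair at $\mu$.
\end{enumerate}
In case (iii), an element of $\Sigma^0$ lies in $(H-\mu)H^2$ if and only if its preimage has $\gamma=0$.
\end{lemma}

\begin{proof}
Items (i) and (ii) follow by variation of constants, since $a<\sqrt{-\mu}$. In (iii), given $F\in\Sigma^0$, exactly one $\gamma$ makes $F+\gamma\cdot g$ orthogonal to all solutions of $Hf=\mu f$. For this $\gamma$, the solutions obtained by variation of constants from $+\infty$ and from $-\infty$ coincide, so they lie in $\Sigma^2$. The orthogonality is necessary for an $H^2$ solution, and such a solution is unique.
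\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rp}]
If $\bm=\bm^1-\bm^2+\bm^3$, then $\bz^{\bm^1}\overline{\bz^{\bm^2}}\bz^{\bm^3}=\bz^\bm\bs^{\mathbf d}$, where $2d_j=|m^1_j|+|m^2_j|+|m^3_j|-|m_j|$. Thus
\[
|\phi[\bz]|^2\phi[\bz]=\sum_{\bm}\bz^\bm N_\bm(\bs,f),
\]
a finite sum in which $N_\bm$ is a polynomial in $\bs$ and $f=(f_{\mathbf n})$. Moreover, $N_\bm(0,f)$ involves only the $f_{\mathbf n}$ with $\|\mathbf n\|\le\|\bm\|-2$. We solve
\begin{equation}\label{sys}
(H-\bm\cdot\bv)f_\bm+N_\bm(\bs,f)=\gamma_\bm\cdot g_\bm\quad(\bm\in\mathbf M),\qquad(f_{\be_j},\phi_j)=1,
\end{equation}
with right hand side $0$ for $\bm\notin\mathbf R$. Order the unknowns by $\|\bm\|$, grouping $\varpi_j$ with $f_{\be_j}$ and $\gamma_\bm$ with $f_\bm$. At $\bs=0$ we take $f_{\be_j}=\phi_j$ and $\bv=\bo$. The system and its linearization are then triangular, and the diagonal blocks are invertible by Assumption \ref{A1} and Lemma \ref{lem:iso}. The implicit function theorem gives a solution for small $\bs$. Since $\bs$ is constant along the vector field $\im\bv\bz$, we obtain \eqref{rp} with $\cR=\sum_{\bm\notin\mathbf M}\bz^\bm N_\bm$.

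Fix $j<k$. At $\bs=0$, the equations \eqref{sys} for $\bm=(l+1)\be_k-l\be_j$ and $\bm=(l+1)\be_j-l\be_k$ are those of \eqref{rec}, apart from the terms $\gamma_\bm\cdot g_\bm$. By Assumption \ref{A2}, $\gamma_\bm(0)\ne0$ for some $\bm=(l+1)\be_k-l\be_j$ with $l\le n_*$. Hence $|z_j|^l|z_k|^{l+1}\lesssim|Z|$, which gives the first bound in \eqref{rpest}. Each monomial in $\cR$ has at least $n_*+1$ conjugated factors, and one more unconjugated factor than conjugated ones. No index occurs in both groups. So it is bounded by $|\bz|\max_{j\ne k}|z_jz_k|^{n_*+1}$, and the second bound follows.
\end{proof}

Let $u$ be as in Theorem \ref{thm:main}. We have $\phi[\bz]=\sum z_j\phi_j+O(|\bz|^3)$ in $\Sigma^2$, and the corresponding expansion for $D_\bz\phi$. The inverse function theorem therefore gives \eqref{main1} with
\begin{equation}\label{orth}
(\eta,\phi_j)=0,\qquad j=1,\dots,N .
\end{equation}
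Abbreviate $\phi=\phi[\bz]$ and $\Theta=\dot\bz+\im\bv\bz$. By \eqref{rp},
\begin{gather}
\im\dot\eta=H\eta+GZ+\cN+\cR-\im D_\bz\phi\,\Theta,\label{eta}\\
\cN:=(2|\phi|^2\eta+\phi^2\bar\eta)+(2\phi|\eta|^2+\bar\phi\eta^2)+|\eta|^2\eta .\label{N}
\end{gather}
Pairing \eqref{eta} with the $\phi_j$, and differentiating $Z$, we find
\begin{equation}\label{ZT}
|\Theta|\lesssim\sum_j|(\cN,\phi_j)|+\delta^2|Z|,\qquad|\im\dot Z-\Lambda Z|\lesssim\delta^2(|Z|+|\Theta|).
\end{equation}

\section{The main estimates}\label{sec:main}

The first estimate concerns arbitrary solutions. Write $\rho=|u|^2$ and $J=\Im(\bar uu')$.

\begin{proposition}[Exterior estimates]\label{prop:ext}
Let $V\in\mathcal V$ and let $u$ be any $H^1$ solution of \eqref{nls}. Then
\begin{equation}\label{ext1}
\lim_{R\to\infty}\limsup_{t\to+\infty}\|u(t)\|_{L^\infty(|x|\ge R)}=0 .
\end{equation}
Moreover, there are numbers $P_\pm$ with the following property. Let $R\ge1$, and let $\varphi\in C^2(\R)$ have finite limits at $\pm\infty$, vanish for $|x|\le R$, and satisfy $|\varphi^{(l)}(x)|\le|x|^{1-l}$ for $l=0,1,2$. Then
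\begin{equation}\label{ext2}
\limsup_{t\to+\infty}\Bigl|\int\varphi J\,dx-\varphi(+\infty)P_+-\varphi(-\infty)P_-\Bigr|\lesssim R^{-1}.
\end{equation}
\end{proposition}

We return to small solutions. Let $X$ be the Hilbert space of functions $f\in H^1_{\rm loc}$ with $f'\in L^2$, with
\[
\|f\|_X^2=\|f'\|_{L^2}^2+\|f\|_-^2,\qquad\|f\|_-:=\|\jx^{-3/2}f\|_{L^2}.
\]
We have $|f(x)|\lesssim\jx^{1/2}\|f\|_X$, so the embedding of $X$ in the weighted space with norm $\|\cdot\|_-$ is compact. Also $f(x)=o(|x|^{1/2})$, so truncation and mollification show that $C_c^\infty$ is dense in $X$.

If $0$ is a resonance, fix a real $g_0\in C_c^\infty$ with $(\psi,g_0)=1$. Otherwise set $g_0=0$. Let $\Pi f=f-(f,g_0)\psi$. For a parameter $A\ge A_0\gg1$ define
\begin{gather*}
\zeta=e^{-\jx/A},\qquad w=\zeta\eta,\qquad c=(w,g_0),\qquad\xi=\Pi w=w-c\psi,\\
\cD=\|\xi\|_X^2+|Z|^2+|\bz|^2|c|^2+|c|^4 .
\end{gather*}
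\emph{All constants are independent of $A$, and no relation between $A$ and $\delta$ is imposed.}

Put $\|f\|_{\rm loc}=\|e^{-a|x|/10}f\|_{L^2}+\|e^{-a|x|/10}f'\|_{L^2}$, so that $|f(x)|\lesssim e^{a|x|/10}\|f\|_{\rm loc}$. For $A\ge20/a$,
\begin{equation}\label{loc}
\|\eta\|_{\rm loc}+A\|\eta-w\|_{\rm loc}\lesssim\|w\|_X\sim\|\xi\|_X+|c|\lesssim\delta .
\end{equation}
Since $|\bz|^2\|w\|_X+\|w\|_X^3\lesssim\delta\cD^{1/2}$, we deduce from \eqref{rpest}, \eqref{N} and \eqref{ZT} that
\begin{equation}\label{small}
\|e^{-a|x|/2}\cN\|_{L^2}+\|\cR\|_{\Sigma^0}+|\Theta|+|\im\dot Z-\Lambda Z|\lesssim\delta\cD^{1/2}.
\end{equation}

We now define the virial operator. If $0$ is a resonance, choose a smooth real $b$ which vanishes near $-\infty$, has $b'\in C_c^\infty$ and $|b'|\le1/2$, and satisfies
\[
b(+\infty)\psi(+\infty)^2=-2\int x\psi\psi'\,dx .
\]
Otherwise set $b=0$. Then $h:=(x+b)\psi'+\frac12b'\psi$ belongs to $\Sigma^2$, and $(h,\psi)=0$. The operator $Kf:=(f,h)g_0-(f,g_0)h$ is antisymmetric, and $K\psi=-h$. Consequently
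\begin{equation}\label{Spsi}
S:=(x+b)\partial_x+\tfrac12(1+b')+K\qquad\text{satisfies}\qquad S\psi=\tfrac12\psi .
\end{equation}
Its truncation and the virial functional are
\[
S_A=\varphi_A\partial_x+\tfrac12\varphi_A'+K,\qquad\varphi_A=b+\int_0^x\zeta^2dy,\qquad\cI=\tfrac12\Im(S_A\eta,\eta).
\]

\begin{proposition}[Virial estimate]\label{prop:vir}
If $A_0$ is large and $\delta_0$ is small, then
\begin{equation}\label{vir}
\cD\le C\bigl(\dot\cI+\|\xi\|_-^2+|Z|^2+A^{-1}|c|^2\bigr).
\end{equation}
\end{proposition}

\begin{proposition}[Smoothing and FGR estimate]\label{prop:sm}
For each $\epsilon>0$ there is $B\ge1$ such that, for every real Lipschitz function $\vartheta(t)$ with compact support,
\begin{multline*}
\int\vartheta^2(\|\xi\|_-^2+|Z|^2)\,dt\le\bigl(C\epsilon^2+C_\epsilon(\delta^2+A^{-2})\bigr)\int\vartheta^2\cD\,dt\\
+C_\epsilon\int\Bigl(A^{-2}\vartheta^2|c|^2+\dot\vartheta^2\bigl(\|\eta\|_{L^2(-B,B)}^2+|Z|^2\bigr)\Bigr)dt .
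\end{multline*}
\end{proposition}

Multiply \eqref{vir} by $\vartheta^2$ and integrate. Fix $\epsilon$ small, which fixes $B$, and then enlarge $A_0$ and reduce $\delta_0$. We obtain, for all $A\ge A_0$ and $\delta<\delta_0$,
\begin{equation}\label{key}
\int\vartheta^2\cD\,dt\le C_*\int\Bigl(-2\vartheta\dot\vartheta\,\cI+A^{-1}\vartheta^2|c|^2+\dot\vartheta^2\bigl(\|\eta\|_{L^2(-B,B)}^2+|Z|^2\bigr)\Bigr)dt .
\end{equation}

The three propositions are proved in Sects.\ \ref{sec:ext}--\ref{sec:sm}. In Sect.\ \ref{sec:end} we derive Theorem \ref{thm:main} from \eqref{key} and Proposition \ref{prop:ext}. Sect.\ \ref{sec:gen} is devoted to Theorem \ref{thm:gen}.

\section{Proof of Proposition \ref{prop:ext} and Theorem \ref{thm:att}}\label{sec:ext}

Here $u$ has arbitrary size. It matters that the constants not marked by a subscript $u$ are independent of $u$.

\begin{lemma}\label{lem:tent}
Let $F$ be bounded and $C^1$ on $[0,\infty)\times[1,\infty)$, and suppose that
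\[
\partial_tF-\lambda^{-1}|\partial_\lambda F|\ge\mathcal G-C_0\lambda^{-4},\qquad\mathcal G(t,\lambda)\ge0 .
\]
Then there is $F_\infty\in\R$ such that, for each $\lambda\ge1$,
\[
\limsup_{t\to+\infty}|F(t,\lambda)-F_\infty|\le\frac{C_0}{2\lambda^2},\qquad
\limsup_{t\to+\infty}\int_t^{t+\lambda^2}\mathcal G(s,\lambda)\,ds\le\frac{2C_0}{\lambda^2}.
\]
\end{lemma}

\begin{proof}
Given $\lambda_1,\lambda_2\ge1$ and $t_2-t_1\ge\max\lambda_i^2$, set
\[
\lambda(t)^2=\min\bigl\{\lambda_1^2+2(t-t_1),\ \lambda_2^2+2(t_2-t)\bigr\}.
\]
Then $\lambda(t_i)=\lambda_i$, $|\dot\lambda|=\lambda^{-1}$ and $\int_{t_1}^{t_2}\lambda^{-4}dt\le\frac12(\lambda_1^{-2}+\lambda_2^{-2})$. Integrate $\frac d{dt}F(t,\lambda(t))\ge-C_0\lambda^{-4}$, and let first $t_2\to\infty$ and then $t_1\to\infty$. This gives
\[
\limsup_tF(t,\lambda_1)-\frac{C_0}{2\lambda_1^2}\le\liminf_tF(t,\lambda_2)+\frac{C_0}{2\lambda_2^2}.
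\]
The first claim holds with $F_\infty$ the supremum over $\lambda_1$ of the left hand side. The second follows by integrating the hypothesis at fixed $\lambda$.
\end{proof}

We have $\dot\rho=-2J'$ and, for a real weight $\varphi(t,x)$,
\begin{equation}\label{mor}
\frac d{dt}\int\varphi J=\int\Bigl(\dot\varphi J+\varphi'\bigl(2|u'|^2+\tfrac12\rho^2\bigr)+\tfrac12\varphi''\rho'-\varphi V'\rho\Bigr).
\end{equation}
Let $\chi(y)=0$ for $y\le1$. For $y>1$ let $\chi'(y)$ be the multiple of $(y-1)^4y^{-10}$ for which $\chi(+\infty)=1$. Then, with $\theta=|\chi''|+y\chi'$,
\[
\int_1^\infty\frac{\theta^4}{(\chi')^3}\,dy<\infty,\qquad\frac{\chi^2}{\chi'}\lesssim y^6\quad(y>1).
\]
In the formulas below, $\chi$, its derivatives and $\theta$ are evaluated at $y=x/\lambda$ when no argument is shown. Set $\cE(t,\lambda)=\lambda^{-1}\int\chi'(|u'|^2+\rho^2)\,dx$. Young's inequality with exponents $2,4,4$, respectively $2,2$, gives for every $\epsilon>0$
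\begin{equation}\label{young}
\lambda^{-2}\int\theta|u||u'|\,dx+\int\chi|V'|\rho\,dx\le\epsilon\cE+C_\epsilon\lambda^{-4}.
\end{equation}
Indeed, the remainders are multiples of $\lambda^{-5}\int\theta^4(\chi')^{-3}dx$ and $\lambda\int|V'|^2\chi^2(\chi')^{-1}dx$.

The function $P(t,\lambda)=\int\chi J\,dx$ is bounded, and $\partial_\lambda P=-\lambda^{-1}\int y\chi'J\,dx$. By \eqref{mor} and \eqref{young},
\begin{equation}\label{P}
\partial_tP-\lambda^{-1}|\partial_\lambda P|\ge\tfrac14\cE-C\lambda^{-4}.
\end{equation}
We apply Lemma \ref{lem:tent} to $P$, and to the same functional for the reflected solution $u(t,-x)$. We find numbers $P_\pm$ such that
\begin{equation}\label{Ppm}
\limsup_{t\to+\infty}\Bigl|\int\chi(\pm x/\lambda)J\,dx-P_\pm\Bigr|\lesssim\lambda^{-2}.
\end{equation}
For dyadic $\lambda\ge2$ let $U_\lambda=\{\lambda/2\le|x|\le2\lambda\}$, and let $U_1=\{|x|\le2\}$. Put $E_\lambda(t)=\int_{U_\lambda}(|u'|^2+\rho^2)\,dx$. Since $\chi'\gtrsim1$ on $[2,16]$, the lemma also gives
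\begin{equation}\label{E}
\limsup_{t\to+\infty}\int_t^{t+\lambda^2}E_\lambda\,ds\lesssim\lambda^{-1}.
\end{equation}
For $\lambda\ge4$ we have used the scale $\lambda/4$. For $\lambda=1,2$ we have used the scale $1$, with the origin moved to $x=-10$.

Let $\sigma\in C^2$ be supported in $U_\lambda$, with $|\sigma^{(l)}|\lesssim\lambda^{-l}$ for $l\le2$. By Young's inequality,
\[
\int_{U_\lambda}\rho\lesssim\lambda^2E_\lambda+\lambda^{-1},\qquad\int_{U_\lambda}|u||u'|\lesssim\lambda E_\lambda+\lambda^{-2}.
\]
Since $|V'|\lesssim\lambda^{-3}$ on $U_\lambda$, it follows from \eqref{mor} and $\dot\rho=-2J'$ that both $f=\int\sigma J$ and $f=\lambda^{-1}\int\sigma\rho$ satisfy
\[
\lambda^{-2}|f|+|\dot f|\lesssim\lambda^{-1}E_\lambda+\lambda^{-4}.
\]
As $|f(t)|\le\int_t^{t+\lambda^2}(\lambda^{-2}|f|+|\dot f|)\,ds$, we conclude from \eqref{E} that
\begin{equation}\label{pt}
\limsup_{t\to+\infty}\Bigl|\int\sigma J\Bigr|\lesssim\lambda^{-2},\qquad\limsup_{t\to+\infty}\Bigl|\int\sigma\rho\Bigr|\lesssim\lambda^{-1}.
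\end{equation}
Fix a smooth dyadic partition of unity $\sum\sigma_\lambda=1$ by such functions, with $\sigma_\lambda\ge0$.

\begin{proof}[Proof of \eqref{ext2}]
Let $L=R+\|\varphi\|_{L^\infty}$ and $\tilde\varphi=\varphi-\sum_\pm\varphi(\pm\infty)\chi(\pm x/L)$. By \eqref{Ppm}, the subtracted terms contribute $\sum_\pm\varphi(\pm\infty)P_\pm$, up to an error $O(L^{-1})$ as $t\to+\infty$. The function $\tilde\varphi$ obeys the same bounds as $\varphi$, up to a constant, and it tends to $0$ at infinity. So the series $\sum_{\lambda\ge R/2}\int\sigma_\lambda\tilde\varphi J$ converges to $\int\tilde\varphi J$ uniformly in $t$. By \eqref{pt}, its terms are $O(\lambda^{-1})$ as $t\to+\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{ext1}]
Let $m(t,x)=\int_{-\infty}^x\rho\,dy$, so that $\dot m=-2J$, and let $F_1(t,\lambda)=\int\chi mJ\,dx$. From \eqref{mor} and the identity $\rho|u'|^2-J^2=(\rho')^2/4$,
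\begin{align*}
\partial_tF_1={}&\int\chi\bigl((\rho')^2+\tfrac12\rho^3\bigr)+\lambda^{-1}\int\chi'\Bigl(m\bigl(2|u'|^2+\tfrac12\rho^2\bigr)+\rho\rho'\Bigr)\\
&+\int m\bigl(\tfrac12\lambda^{-2}\chi''\rho'-\chi V'\rho\bigr).
\end{align*}
The functions $m$ and $u$ are bounded. So, by \eqref{young}, the last two integrals and $\lambda^{-1}\partial_\lambda F_1$ are at most $C_u(\cE+\lambda^{-4})$ in absolute value. By \eqref{P}, Lemma \ref{lem:tent} applies to $F_1+L_uP$ for a large constant $L_u$, with $\mathcal G=\frac12\int\chi\rho^3$. After a reflection we get
\[
\limsup_{t\to+\infty}\int_t^{t+1}\int_{|x|\ge2\lambda}|u|^6\,dx\,ds\le C_u\lambda^{-2}.
\]
Now $u$ is uniformly continuous on $\R^2$, because $u$ is bounded in $H^1$ and $\dot u$ is bounded in $H^{-1}$. This gives \eqref{ext1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:att}]
Let $t_n\to+\infty$. Along a subsequence, $u(t_n+\cdot)$ converges locally uniformly, and weakly in $H^1$ at each time, to a solution $v\in L^\infty(\R,H^1)$. By uniqueness, $v$ is the usual $H^1$ solution. By \eqref{ext1}, $u(t_n)\to v(0)$ in $L^\infty$.

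By \eqref{pt}, $\int\sigma_\lambda|v(t)|^2\lesssim\lambda^{-1}$ for all $t$ and $\lambda$. Summing over $\lambda$, we obtain $\|v(t)\|_{L^2}\lesssim1$ and the second bound in \eqref{att}. Summing \eqref{E} gives $\int_0^1\int(|v'|^2+|v|^4)\,dx\,dt\lesssim1$. Hence the conserved energy of $v$ is at most $C$, which gives the first bound in \eqref{att}. So $v(0)\in\mathcal A$ for a suitable $C_V$, and $\mathcal A$ attracts $u$.

The set $\mathcal A$ is invariant by definition. It is precompact in $L^2\cap L^\infty$ by \eqref{att}, and it is closed by continuous dependence in the weak $H^1$ topology, which follows as above from uniqueness.
\end{proof}

\section{Proof of Proposition \ref{prop:vir}}\label{sec:vir}

Since $S_A$ is antisymmetric, \eqref{eta} gives
\begin{equation}\label{dI}
\dot\cI=\langle S_A\eta,\ H\eta+GZ+\cN+\cR-\im D_\bz\phi\,\Theta\rangle .
\end{equation}

\begin{lemma}\label{lem:q}
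We have $\langle S_A\eta,H\eta\rangle\ge\frac12\|\xi'\|_{L^2}^2-C\|\xi\|_-^2-CA^{-1}\|w\|_X^2$.
\end{lemma}

\begin{proof}
Consider the continuous quadratic form on $X$
\[
\mathfrak q(f)=\int\Bigl((1+b')|f'|^2-\tfrac14b'''|f|^2-\tfrac12(x+b)V'|f|^2\Bigr)+\langle HKf,f\rangle .
\]
Integration by parts shows that $\langle S_A\eta,H\eta\rangle$ is given by the same expression, with $f=\eta$ and with $x+b$ replaced by $\varphi_A$; the second term becomes $-\frac14\varphi_A'''|\eta|^2$. As in \cite{KMM},
\[
\int\Bigl(\zeta^2|\eta'|^2-\tfrac14(\zeta^2)''|\eta|^2\Bigr)=\int\Bigl(|w'|^2+\tfrac12(\log\zeta)''|w|^2\Bigr)=\|w'\|_{L^2}^2-\frac1{2A}\|w\|_-^2 .
\]
The other terms are exponentially localized. Using \eqref{loc} and $|\varphi_A-x-b|\lesssim A^{-1}\jx^2$, we obtain $\langle S_A\eta,H\eta\rangle=\mathfrak q(w)+O(A^{-1}\|w\|_X^2)$.

For $f\in C_c^\infty$, the bilinear form of $\mathfrak q$ evaluated at $(c\psi,f)$ equals
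\[
\tfrac12\langle cS\psi,Hf\rangle+\tfrac12\langle cH\psi,Sf\rangle .
\]
This is zero by \eqref{Spsi} and $H\psi=0$. By density it is zero for all $f\in X$. Therefore $\mathfrak q(w)=\mathfrak q(\xi)\ge\frac12\|\xi'\|_{L^2}^2-C\|\xi\|_-^2$.
\end{proof}

Put $\ell=\|\xi\|_X+A^{-1}|c|$. By \eqref{loc} and \eqref{Spsi},
\begin{equation}\label{r}
\|\eta-c\psi\|_{\rm loc}+\bigl\|e^{-a|x|/5}(S_A\eta-\tfrac12c\psi)\bigr\|_{L^2}\lesssim\ell\lesssim\delta .
\end{equation}
The functions $GZ$ and $\phi_j$ are orthogonal to $\psi$, and $D_\bz\phi\,\Theta=\sum\Theta_j\phi_j+O(|\bz|^2|\Theta|)$ in $\Sigma^0$. Hence, by \eqref{rpest} and \eqref{small},
\begin{align}
|\langle S_A\eta,GZ+\cR-\im D_\bz\phi\,\Theta\rangle|&\lesssim\ell(|Z|+|\Theta|)+|\bz|^2|c|(|Z|+|\Theta|)\notag\\
&\lesssim\ell|Z|+\delta(\cD+\ell^2).\label{src}
\end{align}

We turn to the three parts of \eqref{N}. For the linear part, \eqref{r} gives
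\begin{align}
\langle S_A\eta,2|\phi|^2\eta+\phi^2\bar\eta\rangle&\ge\tfrac12|c|^2\int|\phi|^2\psi^2-C|\bz|^2\ell(|c|+\ell)\notag\\
&\ge c_1|\bz|^2|c|^2-C\delta(\cD+\ell^2)\label{lin}
\end{align}
for some $c_1>0$. Indeed, either $c=0$, or $\psi\ne0$ and the functions $\phi_j\psi$ are linearly independent. For the quadratic part,
\begin{equation}\label{quad}
|\langle S_A\eta,2\phi|\eta|^2+\bar\phi\eta^2\rangle|\lesssim|\bz|(|c|+\ell)^3,
\end{equation}
and so this term is at most $\frac{c_1}2|\bz|^2|c|^2+C|c|^4+C\delta^2\ell^2$. For the cubic part, integration by parts gives
\begin{align}
\langle S_A\eta,|\eta|^2\eta\rangle&=\tfrac14\int(\zeta^2+b')|\eta|^4+\langle K\eta,|\eta|^2\eta\rangle\notag\\
&\ge\tfrac14\int\zeta^2|\eta|^4-C|c|^4-C\delta^2\ell^2 .\label{cub}
\end{align}
Since $\zeta^2|\eta|^4\ge|w|^4\ge\frac18|c\psi|^4-|\xi|^4$, for any $L\ge1$ we have
\[
\int\zeta^2|\eta|^4\ge\tfrac18|c|^4\int_{-L}^L\psi^4-C_L\delta^2\|\xi\|_X^2 .
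\]
If $0$ is a resonance, then $\int_{-L}^L\psi^4\to\infty$ as $L\to\infty$. We fix $L$ so that this term exceeds by $|c|^4$ the multiples of $|c|^4$ lost in \eqref{quad} and \eqref{cub}. If $0$ is not a resonance, then $c=0$ and we take $L=1$. Collecting the estimates,
\[
\dot\cI\ge\tfrac12\|\xi'\|_{L^2}^2+\tfrac{c_1}2|\bz|^2|c|^2+|c|^4-C\Bigl(\|\xi\|_-^2+\ell|Z|+A^{-1}\|w\|_X^2+\delta(\cD+\ell^2)\Bigr).
\]
Apply Young's inequality to $\ell|Z|$, and use $\ell^2\le2\|\xi\|_X^2+2A^{-2}|c|^2$ and \eqref{loc}. For $A_0$ large and $\delta_0$ small we obtain \eqref{vir}. \qed

\section{Proof of Proposition \ref{prop:sm}}\label{sec:sm}

The following lemma treats the threshold, the eigenvalues and the resonant frequencies together.

\begin{lemma}\label{lem:obs}
For each $\epsilon>0$ there is $B\ge1$ such that, for all $\tau\in\R$, $f\in X$ and $Y\in(\C^2)^{\mathbf R}$,
\begin{multline*}
\|\Pi f\|_-+|Y|\le\epsilon\|\Pi f\|_X\\
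+B\Bigl(\|(H-\tau)f+GY\|_{L^2(-B,B)}+|(\Lambda-\tau)Y|+\sum_j|(f,\phi_j)|\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Suppose that the inequality with $B=n$ fails for $\tau_n,f_n,Y_n$. Write $f_n=\xi_n+c_n\psi$ with $\xi_n=\Pi f_n$, and normalize so that $\|\xi_n\|_-+|Y_n|=1$. Then $\|\xi_n\|_X\le\epsilon^{-1}$. Along a subsequence, $\xi_n\rightharpoonup\xi_*$ in $X$, $Y_n\to Y$ and $\tau_n\to\tau\in[-\infty,\infty]$. By compactness, and since $(\psi,\phi_j)=0$,
\[
\|\xi_*\|_-+|Y|=1,\qquad\Pi\xi_*=\xi_*,\qquad(\xi_*,\phi_j)=0\ \text{ for all }j .
\]
Moreover $(\Lambda-\tau_n)Y_n\to0$ and, in the sense of distributions,
\begin{equation}\label{lim}
(H-\tau_n)\xi_n+GY_n-\tau_nc_n\psi\to0 .
\end{equation}
We get a contradiction by showing that $Y=0$ and $\xi_*=0$.

If $\tau=\pm\infty$, then $Y=0$. Dividing \eqref{lim} by $\tau_n$ and applying $\Pi$ gives $\xi_*=0$.

Let $\tau$ be finite. Testing \eqref{lim} with $g_0$ shows that $\tau_nc_n$ has a limit $\nu$, with $\nu=0$ if $0$ is not a resonance. Thus
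\[
(H-\tau)\xi_*+GY=\nu\psi,\qquad(\Lambda-\tau)Y=0 .
\]
If $\tau=0$, then $Y=0$ and $\xi_*''=V\xi_*-\nu\psi$. Here $V\xi_*$ decays exponentially and $\xi_*'\in L^2$, so $\nu=0$ and $\xi_*'$ decays exponentially. Hence $\xi_*$ is a bounded solution of $H\xi_*=0$, that is, a multiple of $\psi$. So $\xi_*=\Pi\xi_*=0$.

If $\tau\ne0$, then $f=\xi_*+\nu\psi/\tau\in X$ solves $(H-\tau)f+GY=0$. The equation shows that $f\in H^{-1}$. Together with $f'\in L^2$ this gives $f\in H^1$, and then $f\in H^2$. By Assumption \ref{A1}, $Y_\bm$ can be nonzero for at most one $\bm$, the one with $\bm\cdot\bo=\tau$. Pairing the equation with the basis of solutions to which $g_\bm$ is dual gives $Y_\bm=0$. So $f\in H^2$ solves $Hf=\tau f$ and is orthogonal to all eigenfunctions. Hence $f=0$ and $\xi_*=\Pi f=0$.
\end{proof}

Fix $\epsilon$ and the corresponding $B$. By \eqref{eta},
\[
(H-\im\partial_t)w+GZ=(1-\zeta)GZ-2\zeta'\eta'-\zeta''\eta-\zeta(\cN+\cR-\im D_\bz\phi\,\Theta).
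\]
By \eqref{orth}, $(w,\phi_j)=(w-\eta,\phi_j)$. So \eqref{loc} and \eqref{small} give, at each time,
\begin{multline*}
\|(H-\im\partial_t)w+GZ\|_{L^2(-B,B)}+|(\Lambda-\im\partial_t)Z|+\sum_j|(w,\phi_j)|\\
\lesssim_B(\delta+A^{-1})\cD^{1/2}+A^{-1}|c| .
\end{multline*}
Apply Lemma \ref{lem:obs}, for each $\tau$, to
\[
f=\int e^{\im\tau t}\vartheta w\,dt,\qquad Y=\int e^{\im\tau t}\vartheta Z\,dt .
\]
Square the result, integrate in $\tau$ and use Plancherel's theorem. Commuting $\vartheta$ with $\partial_t$ produces the terms $\dot\vartheta w$ and $\dot\vartheta Z$, and $|w|\le|\eta|$. This is Proposition \ref{prop:sm}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:end}

Given $t_1<t_2$ and $T\ge1$, we use in \eqref{key} the function $\vartheta$ which equals $1$ on $[t_1,t_2]$, vanishes outside $[t_1-T,t_2+T]$, and is affine on the two remaining intervals. We call these two intervals the ramps.

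\begin{proof}[Proof of \eqref{main4}]
Here $c=0$. Take $A=\max(A_0,2/\alpha)$ and $T=1$. Since $|\cI|\lesssim A\delta^2$, letting $t_1\to-\infty$ and $t_2\to+\infty$ in \eqref{key} gives $\int_\R\cD\,dt\lesssim A\delta^2$. We conclude by \eqref{small} and by $\|e^{-\alpha\jx}\eta\|_{H^1}\lesssim_\alpha\|w\|_X$.
\end{proof}

From now on $0$ may be a resonance. Let $R_0\ge B$ be such that $g_0$ is supported in $[-R_0,R_0]$. Set $\cI_\infty=\frac12\sum_\pm\varphi_A(\pm\infty)P_\pm$, a constant which depends on $A$ and $u$. Since $\int\vartheta\dot\vartheta\,dt=0$, we may replace $\cI$ by $\cI-\cI_\infty$ in \eqref{key}.

\begin{lemma}\label{lem:I}
For $R\ge R_0$ and $A\ge A_0$,
\[
\limsup_{t\to+\infty}\Bigl(|\cI(t)-\cI_\infty|-C_R\|\eta(t)\|_{L^2(-2R,2R)}\Bigr)\le CR^{-1},
\]
with $C$ and $C_R$ independent of $A$.
\end{lemma}

\begin{proof}
We have $2\cI=\int\varphi_A\Im(\bar\eta\eta')+\Im(K\eta,\eta)$, and $|\varphi_A^{(l)}|\lesssim\jx^{1-l}$ for $l\le2$, uniformly in $A$. Using a smooth cutoff at scale $R$, split $\varphi_A$ into a part supported in $|x|\le2R$ and a part supported in $|x|\ge R$. The first part and the term with $K$ contribute at most $C_R\|\eta\|_{L^2(-2R,2R)}$. In the second part we may replace $\Im(\bar\eta\eta')$ by $J$, with an error $O(R^{-1})$, because $u-\eta$ is bounded in $\Sigma^2$. Then we apply \eqref{ext2}.
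\end{proof}

\begin{proof}[Proof of \eqref{main2}]
For $T\ge1$ take $A=A_0+T^2$, and set
\[
d(T)=\limsup_{t\to+\infty}\int_t^{t+T}\cD\,ds<\infty .
\]
Since $\cD\lesssim1$, we have $\|\eta\|_{L^2(-2R,2R)}\le C_R\cD^{1/4}$ uniformly in $A$. Use \eqref{key} with $[t_1,t_2]=[t,t+T]$ and ramps of length $T$. The last two terms of \eqref{key} are $O(T/A+1/T)=O(1/T)$. By Lemma \ref{lem:I} and H\"older's inequality on the ramps,
\[
d(T)\le CR^{-1}+C_R\bigl(d(T)/T\bigr)^{1/4}+CT^{-1}\qquad\text{for all }R\ge R_0 .
\]
With $R=R_0$, this shows that $d$ is bounded on $[1,\infty)$. Letting $T\to\infty$ and then $R\to\infty$, we see that $d(T)\to0$. For every $R$ and $T$,
\[
\limsup_{t\to+\infty}\int_t^{t+1}\bigl(\|\eta\|_{L^2(-R,R)}^4+|Z|^2\bigr)ds\le C_R\,d(T).
\]
The left hand side does not depend on $T$, so it is zero. Both $\eta$ and $Z$ are uniformly continuous. Hence $Z\to0$, and $\eta\to0$ locally uniformly. By \eqref{ext1} and the decay of $\phi[\bz]$, we obtain $\|\eta(t)\|_{L^\infty}\to0$. Finally $\Theta\to0$ by \eqref{ZT}.
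\end{proof}

\begin{proof}[Proof of \eqref{main3}]
Let $\beta=\|u\|_{L^2}^2-\|\eta\|_{L^2}^2$. By \eqref{main2}, $\beta=\|\phi[\bz]\|_{L^2}^2+o(1)$ as $t\to+\infty$. We claim that $\beta$ converges.

By mass conservation, $\dot\beta=-2\Im(\im\dot\eta,\eta)$. We insert \eqref{eta}. The terms $H\eta$ and $|\eta|^2\eta$ contribute nothing. The rest of $\cN$ contributes $O(|\bz|^2\|w\|_X^2+|\bz|\|w\|_X^3)=O(\cD)$. The term $GZ$ contributes $O(\ell|Z|)$, by \eqref{r} and $(GZ,\psi)=0$. By \eqref{rpest} and \eqref{orth}, the last two terms contribute $O(|\bz|^2(|Z|+|\Theta|)\|w\|_X)=O(\cD)$. Thus, for every $A\ge A_0$,
\begin{equation}\label{beta}
|\dot\beta|\lesssim\cD+A^{-2}|c|^2 .
\end{equation}

Suppose that $\beta$ does not converge. Then there are $0<\beta_1<\beta_2$ and intervals $[t_n,t_n']$, with $t_n\to+\infty$, such that $\beta(t_n)=\beta_1$, $\beta(t_n')=\beta_2$ and $\beta\ge\beta_1$ on $[t_n,t_n']$. For large $n$ we have $|\bz|^2\ge\beta_1/2$ on these intervals. Fix $A\ge A_0$ so large that $(1+C_*)A^{-1}\le\beta_1/4$. Then
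\[
(1+C_*)A^{-1}|c|^2\le\tfrac12\cD\qquad\text{on }[t_n,t_n'] .
\]
Use \eqref{key} on $[t_n,t_n']$ with ramps of length $1$. The term with $|c|^2$ is absorbed on $[t_n,t_n']$. On the ramps, $c$, $Z$ and $\|\eta\|_{L^2(-B,B)}$ tend to $0$ as $n\to\infty$. So does $\cI-\cI_\infty$, by \eqref{main2} and Lemma \ref{lem:I}, since $R$ is arbitrary. Therefore $\int_{t_n}^{t_n'}\cD\,dt\to0$. By \eqref{beta} this gives $\beta_2=\beta_1$, a contradiction.

Hence $\|\phi[\bz(t)]\|_{L^2}$ converges. If the limit is $0$, then $\bz\to0$. Otherwise $|\bz|$ is eventually bounded below. By \eqref{rpest} and $Z\to0$, we have $z_jz_k\to0$ for all $j\ne k$. By continuity, there is then a single index $j$ such that $z_k\to0$ for all $k\ne j$. The map $r\mapsto\|\phi[r\be_j]\|_{L^2}=r\|f_{\be_j}(r^2\be_j)\|_{L^2}$ is strictly increasing for small $r\ge0$. So $|z_j|$ converges.
\end{proof}

\begin{remark}
The defocusing sign cannot be dropped from Theorem \ref{thm:main}, as the small solitons for $V=0$ show. If $0$ is not a resonance, however, \eqref{main3} and \eqref{main4} hold also in the focusing case, with $\delta_0$ depending on $\alpha$. Indeed, then $c=0$, and the sign enters Sect.\ \ref{sec:vir} only through the first integral in \eqref{cub}. This is absorbed, at fixed $A$, by the inequality $\int\zeta^2|\eta|^4\lesssim A^2\|\eta\|_{L^\infty}^2\|w'\|_{L^2}^2$ of \cite{KMM}, which follows by integrating by parts in $\int e^{2|x|/A}|w|^4$. Then $\cD\in L^1(\R)$, so $Z\to0$, $\eta\to0$ locally, and $\dot\beta\in L^1(\R)$ by \eqref{beta}.
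\end{remark}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

\begin{proof}[Proof of (ii)]
Take $a\in(0,a_0)$ with $a^2<|\mu_l|,|\nu_l|$ for $0\le l\le n$, and a dual pair $g_l$ at $\mu_l$ for $n_{jk}\le l\le n$. For potentials near $V$, solve \eqref{rec} with $\gamma_l\cdot g_l$ on the right hand side of the first equation when $l\ge n_{jk}$. By Lemma \ref{lem:iso} and the implicit function theorem, $\omega_j$, $\omega_k$, $p_l$, $q_l$ and $\gamma_l$ depend smoothly on the potential. The original recursion is solvable up to order $n$ exactly when all the $\gamma_l$ vanish. So it suffices to show that the differential of $(\gamma_l)_{n_{jk}\le l\le n}$ at $V$ is onto.

Suppose instead that $\sum\alpha_l\cdot d\gamma_l=0$ for some $\alpha_l\in\R^2$, not all zero. Decreasing $n$, we may assume that $\alpha_n\ne0$.

\emph{The adjoint system.} We construct bounded real functions $\tilde q_l,\tilde p_l$ for $l=n,n-1,\dots,0$ by solving
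\begin{equation}\label{adj}
\begin{aligned}
(H-\mu_l)\tilde q_l+\sum_{l_1,l_2\ge0}\bigl(2p_{l_1}q_{l_2}\tilde q_{l'}+q_{l_1}q_{l_2}\tilde p_{l'}\bigr)&=0,\\
(H-\nu_l)\tilde p_l+\sum_{l_1,l_2\ge0}\bigl(2p_{l_1}q_{l_2}\tilde p_{l'}+p_{l_1}p_{l_2}\tilde q_{l'}\bigr)&=0 .
\end{aligned}
\end{equation}
Here $l'=l+l_1+l_2+1$, and terms with $l'>n$ are omitted. At negative frequencies we use Lemma \ref{lem:iso}. For $l=0$ this means allowing a multiple of $\phi_k$, respectively $\phi_j$, on the right hand side. When $\mu_l>0$, we select the solution with $((\tilde q_l,g_l^1),(\tilde q_l,g_l^2))=\alpha_l$. In particular $\tilde p_n=0$, and $\tilde q_n$ is a nonzero solution of $H\tilde q_n=\mu_n\tilde q_n$.

Differentiate the equations for $p_l$ and $q_l$, $0\le l\le n$, in a direction $W\in\mathcal V$. Pair them with $\tilde q_l$ and $\tilde p_l$, respectively, and sum. By \eqref{adj}, and since $(d\phi_j,\phi_j)=(d\phi_k,\phi_k)=0$, all the terms containing $dp_l$ or $dq_l$ cancel. We are left with
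\[
0=\sum_l\alpha_l\cdot d\gamma_l[W]=\int W\mathcal K-\sum_l\bigl(d\mu_l[W](p_l,\tilde q_l)+d\nu_l[W](q_l,\tilde p_l)\bigr),
\]
where $\mathcal K=\sum_{l=0}^n(p_l\tilde q_l+q_l\tilde p_l)$. Since $d\omega_i[W]=\int W\phi_i^2$, it follows that
\begin{equation}\label{span}
\mathcal K\in\operatorname{span}\{\phi_j^2,\phi_k^2\}.
\end{equation}
We contradict this by finding an oscillating term in $\mathcal K$.

\emph{Extreme terms.} Put $\kappa_i=\sqrt{-\omega_i}$, $\kappa=\kappa_j+\kappa_k$ and $\sigma=\sqrt{\mu_n}$. To the right of the support of $V$, all the functions above are finite sums of polynomials times exponentials. In $p_l$ and $q_l$ all exponents are real, because these functions decay. In $\tilde q_l$ and $\tilde p_l$ we look only at the exponents with imaginary part $\sigma$. They all originate from the term $e^{\im\sigma x}$ of $\tilde q_n$, whose coefficient is nonzero.

By induction, the fastest decaying among these terms are constant multiples of
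\begin{align*}
&e^{-(\kappa_k+l\kappa)x}\ \text{ in }p_l,&&e^{-(\kappa_j+l\kappa)x}\ \text{ in }q_l,\\
&e^{(\im\sigma-(n-l)\kappa)x}\ \text{ in }\tilde q_l,&&e^{(\im\sigma-2\kappa_k-(n-l-1)\kappa)x}\ \text{ in }\tilde p_l .
\end{align*}
We call them extreme terms. They solve \eqref{rec} and \eqref{adj} with $V=0$, and are uniquely determined by those of $p_0$, $q_0$ and $\tilde q_n$. Indeed, for $l\ge1$ we have $(\kappa_k+l\kappa)^2>-\mu_l$ and $(\kappa_j+l\kappa)^2>-\nu_l$, since $0<\Omega<\kappa^2$. Thus the decaying homogeneous solutions in \eqref{rec} decay more slowly than the extreme terms. For $l<n$, no homogeneous solution in \eqref{adj} has an exponent with imaginary part $\sigma$. The coefficient of $e^{(\im\sigma-\kappa_k-n\kappa)x}$ in $\mathcal K$ is therefore computed from the extreme terms alone.

\emph{An explicit solution.} When $V=0$, the recursion \eqref{rec} says that $\mathsf P=\sum p_le^{\mu_l\tau}$ and $\mathsf Q=\sum q_le^{-\nu_l\tau}$ solve
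\begin{equation}\label{heat}
\partial_\tau\mathsf P=-\mathsf P''+\mathsf P^2\mathsf Q,\qquad\partial_\tau\mathsf Q=\mathsf Q''-\mathsf Q^2\mathsf P .
\end{equation}
Likewise, \eqref{adj} says that $\tilde{\mathsf P}=\sum\tilde p_le^{\nu_l\tau}$ and $\tilde{\mathsf Q}=\sum\tilde q_le^{-\mu_l\tau}$ solve the linearization of \eqref{heat}, at the orders $0\le l\le n$. The function $\mathcal K$ is the $\tau$-independent term of $\mathsf P\tilde{\mathsf Q}+\mathsf Q\tilde{\mathsf P}$.

We use a classical B\"acklund transformation, which is checked by direct substitution: if $\partial_\tau\Psi=\Psi''$, then
\[
\mathsf P=1/\Psi,\qquad\mathsf P\mathsf Q=-2(\log\Psi)''
\]
solves \eqref{heat}. Take
\[
\Psi=b_1e^{\kappa_kx+\kappa_k^2\tau}(1+b_2\mathsf y+\epsilon\mathsf E),\qquad\mathsf y=e^{-\kappa x+\Omega\tau},\quad\mathsf E=e^{(\im\sigma-\kappa_k)x-n\Omega\tau},
\]
with $\tau$ very negative. At $\epsilon=0$,
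\[
\mathsf P=\frac{b_1^{-1}e^{-\kappa_kx+\omega_k\tau}}{1+b_2\mathsf y},\qquad\mathsf Q=\frac{-2\kappa^2b_1b_2\,e^{-\kappa_jx-\omega_j\tau}}{1+b_2\mathsf y}.
\]
Choose $b_1,b_2\ne0$ to match the tails of $\phi_k$ and $\phi_j$. Expanding in powers of $\mathsf y$ then gives the extreme terms of all the $p_l$ and $q_l$. The $\epsilon$-derivative at $\epsilon=0$ solves the linearized system. Its $\mathsf Q$-component starts with $-2b_1(\im\sigma-\kappa_k)^2e^{\im\sigma x-\mu_n\tau}$, and its $\mathsf P$-component starts at the order $e^{\nu_{n-1}\tau}$. Up to a nonzero factor, it therefore gives the extreme terms of all the $\tilde q_l$ and $\tilde p_l$. Finally,
\[
\partial_\epsilon(\mathsf P\mathsf Q)\big|_{\epsilon=0}=-2\Bigl(\frac{\mathsf E}{1+b_2\mathsf y}\Bigr)'',
\]
and the $\tau$-independent term of this expression is
\[
-2(-b_2)^n(\im\sigma-\kappa_k-n\kappa)^2e^{(\im\sigma-\kappa_k-n\kappa)x}\ne0 .
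\]
This contradicts \eqref{span}.
\end{proof}

\begin{proof}[Proof of (i)]
It suffices to show that every nonempty open set $O\subset\mathcal V$ contains a ball on which the hypotheses hold.

The Wronskian of the two Jost solutions at zero energy is analytic in $V$. It vanishes exactly when $0$ is a resonance, and it is nonzero when $V\ge0$ and $V\not\equiv0$. So we may shrink $O$ to a ball on which it does not vanish. There $N$ is constant, and we may assume that $N\ge2$.

The functions $\phi_j^2$ have different decay rates and so are linearly independent. Hence $V\mapsto\bo$ is a submersion, and $O$ contains a potential with rationally independent eigenvalues. For this potential let $n_*=\max n_{jk}$. Shrink $O$ again, so that Assumption \ref{A1} holds throughout it and the $n_{jk}$ are constant.

For each pair $j<k$, the set of $V\in O$ for which \eqref{rec} is solvable up to order $n_{jk}$ is closed in $O$. It has empty interior, by (ii) and the density of $C_c^\infty$ in $\mathcal V$. The complement of these finitely many sets contains the required ball.
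\end{proof}

\begin{thebibliography}{99}
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{Chen} G. Chen, Long-time dynamics of small solutions to 1d cubic nonlinear Schr\"odinger equations with a trapping potential, arXiv:2106.10106.
\bibitem{CP} G. Chen and F. Pusateri, On the 1d cubic NLS with a non-generic potential, arXiv:2205.01487.
\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 62 (2009).
\bibitem{CM15} S. Cuccagna and M. Maeda, On small energy stabilization in the NLS with a trapping potential, Anal. PDE 8 (2015).
\bibitem{CM21} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, arXiv:2004.01366.
\bibitem{CM22} S. Cuccagna and M. Maeda, On selection of standing wave at small energy in the 1D cubic Schr\"odinger equation with a trapping potential, arXiv:2109.08108.
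\bibitem{CM25} S. Cuccagna and M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, arXiv:2404.14287.
\bibitem{CM24} S. Cuccagna and M. Maeda, On small energy solutions of the nonlinear Schr\"odinger equation in 1D with a generic trapping potential with a single eigenvalue, arXiv:2409.20191.
\bibitem{DT} P. Deift and E. Trubowitz, Inverse scattering on the line, Comm. Pure Appl. Math. 32 (1979).
\bibitem{Dod} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).
\bibitem{GZ} Gang Zhou, Perturbation expansion and $N$-th order Fermi golden rule of the nonlinear Schr\"odinger equations, arXiv:math/0610381.
\bibitem{KM} M. Kowalczyk and Y. Martel, Kink dynamics under odd perturbations for $(1+1)$-scalar field models with one internal mode, Math. Res. Lett. 31 (2024).
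\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, J. Eur. Math. Soc. 24 (2022).
\bibitem{PP} J. M. Palacios and F. Pusateri, Local energy control in the presence of a zero-energy resonance, arXiv:2401.02623.
\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Pol} N. Polneau, Long time behavior of small solutions of NLS with non-generic potentials in one dimension, arXiv:2607.01509.
\bibitem{SS} A. Soffer and G. Stewart, Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential, arXiv:2402.11366.
\bibitem{SW99} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
\bibitem{SW04} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, Rev. Math. Phys. 16 (2004).
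\bibitem{Tao} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential, Dyn. Partial Differ. Equ. 5 (2008).
\end{thebibliography}

\end{document}
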